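\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\title[Rationally convex domains in dimension two]{The topology of rationally convex domains in complex dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{criterion}[theorem]{Criterion}

\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\hgt}{\operatorname{ht}}
\renewcommand{\Re}{\operatorname{Re}}
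\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
We show that every compact domain in $\C^2$ built from handles of index at most $2$ is topologically isotopic to a rationally convex one. For open sets the corresponding handle condition is necessary and sufficient. This extends a theorem of Cieliebak and Eliashberg to the dimension in which its smooth version is false.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Rational convexity and tame domains}
The {\em rational hull} of a compact set $K\subset\C^n$ is
$$
 \wh K:=\{z\in\C^n\mid \text{every polynomial vanishing at $z$ has a zero on $K$}\},
$$
and $K$ is {\em rationally convex} if $\wh K=K$. This property passes to intersections. An open set is {\em rationally convex} if it contains the rational hull of each of its compact subsets. The interior of a rationally convex compact set is pseudoconvex. So is a rationally convex open set, being an increasing union of such interiors.

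As in \cite{CE15}, we write $d^\C\phi=d\phi\circ i$, and we use the word {\em $i$-convex} both for strictly plurisubharmonic functions and for strictly pseudoconvex hypersurfaces and domains. A {\em domain} is compact with smooth boundary, and need not be connected. A {\em tame domain} in $\C^2$ is a compact topological $4$-dimensional submanifold with bicollared boundary. A {\em $2$-handlebody} is a compact smooth $4$-manifold carrying a Morse function which has the boundary as its regular maximal level and has no critical points of index $>2$.

\subsection{Topology of rationally convex domains in $\C^2$}
Cieliebak and Eliashberg \cite{CE15} proved that a domain in $\C^n$, $n\geq3$, can be made rationally convex by a smooth isotopy exactly when it is built from handles of index $\leq n$. For $n=2$ this fails for two separate reasons.

First, some $2$-handlebodies, such as $S^2\times D^2$, carry no Stein structure. Gompf \cite{Go05,Go20} overcame this by using topological isotopies. He showed that a tame $2$-handlebody in a complex surface can be moved so that it has Stein interior and is an intersection of Stein open sets.

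Second, rational convexity has obstructions of its own. Nemirovski and Siegel \cite{NS16} found $i$-convex domains in $\C^2$ which are not diffeomorphic to rationally convex $i$-convex ones. Mark and Tosun \cite{MT22} proved that no Brieskorn homology sphere, with its standard orientation, bounds a rationally convex $i$-convex domain in $\C^2$. Recently Nemirovski, Reppekus and Shcherbina \cite{NRS26} showed that these obstructions apply to all compact sets with $C^1$ boundary.

Our first result says that obstructions of the second kind also disappear in the topological category.

\begin{theorem}\label{thm:compact}
Let $W\subset\C^2$ be a tame domain homeomorphic to a $2$-handlebody. Then an ambient topological isotopy, supported in any given neighborhood of $W$, carries $W$ to a rationally convex tame domain $W'$. Moreover, $\p W'$ is smooth and $i$-convex outside a compact totally disconnected set.
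\end{theorem}

By \cite[Theorem 5.14]{NRS26}, the isotopy cannot in general be of class $C^1$, even if $W$ is $i$-convex. Our second result is a complete characterization for open sets. Here a {\em topological isotopy} of $U$ is a homotopy of its inclusion through open embeddings.

\begin{theorem}\label{thm:open}
An open set $U\subset\C^2$ is topologically isotopic to a rationally convex open set if and only if, for some smooth structure, it admits an exhausting Morse function without critical points of index $>2$. In particular, every domain of holomorphy in $\C^2$ is topologically isotopic to a rationally convex one.
\end{theorem}

With ``Stein'' in place of ``rationally convex'', the first sentence is the theorem of \cite{Go05}. Note that if a tame domain satisfies the conclusion of Theorem~\ref{thm:compact}, then its interior satisfies the condition of Theorem~\ref{thm:open}. So the hypothesis of Theorem~\ref{thm:compact} is necessary, except possibly for the finiteness of the number of handles. We do not settle that point.

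Theorem~\ref{thm:compact} applies to $S^2\times D^2$ and to the disc bundles excluded in \cite{NS16}. It also applies to the Mazur manifold bounded by $\Sigma(2,5,7)$ \cite{AK79}, so this Brieskorn sphere bounds a rationally convex tame domain with either orientation.

Call $K\subset\C^2$ a {\em tame $2$-complex} if it is a compact subpolyhedron of dimension $\leq2$ for some PL structure on a neighborhood. Closed locally flat surfaces are examples, since they have normal bundles \cite[\S9.3]{FQ90}.

\begin{cor}\label{cor:complex}
For every tame $2$-complex $K\subset\C^2$ there are compactly supported homeomorphisms $F$ of $\C^2$, arbitrarily $C^0$-close to the identity, such that $F(K)$ is rationally convex. In particular, every knot type of locally flat $2$-spheres has a rationally convex representative.
\end{cor}

Gupta and Shafikov \cite{GS16} asked whether $\C^2$ contains a rationally convex topological $2$-sphere. An affirmative answer, without control of the isotopy class, is stated in the preprint \cite{BS18}. However, the faces of the surfaces built there are swept out by Jordan curves in complex lines, and by the argument principle the planar discs bounded by these curves lie in the rational hull.

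\subsection{Symplectic topology of the construction}
Like Gompf, we replace $2$-handles by towers of immersed discs and embedded surfaces, as in the work of Casson \cite{Ca86} and Freedman--Quinn \cite{FQ90}. To keep rational convexity we take the stages to be Lagrangian. A Lagrangian surface has symplectic area zero, so each stage must be {\em exact} before the next one can be attached. For immersed discs this means that all double points have action zero. We achieve this by allowing singularities.

A point of a Lagrangian surface is {\em conical} if, in a Darboux chart centered there, the surface is the cone over a Legendrian link in $S^3$. For example, a transverse double point is the cone over a Hopf link. A conical point is {\em unknotted} if its link is a smoothly trivial knot. To {\em smooth} a surface is to replace each unknotted cone by a boundary parallel disc. A {\em kink} is the standard local double point, recalled in Section~\ref{sec:kinks}.

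\begin{theorem}\label{thm:annulus}
Consider $T^*(\R_x\times S^1_t)$ with the form $y\,dx+u\,dt$. For all $c\neq0$ and $\eta>0$ there is a singular Lagrangian annulus $\Gamma$, equal to the zero section outside a compact subset of $O=\{0<x<1,\ |y|<\eta,\ |u|<\eta\}$, such that:
\begin{itemize}
\item[(a)] its singularities are finitely many unknotted conical points and transverse double points;
\item[(b)] $y\,dx+u\,dt$ has a primitive which is a continuous function on the set $\Gamma$, and equals $0$ for $x\leq0$ and $c$ for $x\geq1$;
\item[(c)] the smoothing of $\Gamma$ is isotopic, with compact support in $O$, to the zero section with a positive number of kinks.
\end{itemize}
\end{theorem}

The point is that $c$ may be arbitrarily large compared with $\eta$. Adjusting the actions of double points is an idea of Eliashberg and Murphy \cite{EM13} in higher dimensions. In dimension four, the closest results known to us are Lin's exact Lagrangian caps \cite{Lin16}, whose description of Lagrangians by moving plane curves we follow, Dimitroglou Rizell's approximation of totally real concordances \cite{DR24}, and the use of exact surfaces with conical points by Dimitroglou Rizell and Lawrence \cite{DRL25} to produce rationally convex surfaces of genus $\geq2$.

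\subsection{Polynomial convexity}
For $n\geq3$, a domain built from handles of index $\leq n$ is isotopic to a polynomially convex one as soon as $H_n(W;G)=0$ for all $G$ \cite{CE15}. This statement has no topological version for $n=2$. Indeed, polynomially convex sets in $\C^2$ have simply connected complement \cite{Fo94}, while some contractible $2$-handlebodies in $\C^2$ do not \cite{Li03}.

\section{Topological preliminaries}\label{sec:top}

\subsection{Handles and their smoothing}
In $\R^4=\R^j_x\times\R^{4-j}_y$ put $E=\{|x|\geq1\}$ and $h=D^j\times D^{4-j}$. A {\em $j$-handle chart} for a tame domain $A\subset\C^2$ is an open topological embedding $e:\R^4\to\C^2$ with $e^{-1}(A)=E$. Its {\em handle} is $e(h)$. A chart can be shrunk into any neighborhood of its handle. A {\em change of chart} replaces $e$ by $e\circ\theta$, where $\theta$ is a compactly supported homeomorphism of $\R^4$ with $\theta(E)=E$. By Alexander's trick, every compactly supported homeomorphism of $\R^4$ is isotopic to the identity with compact support.

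\begin{theorem}[Quinn {\cite[2.2.2]{Qu82}}, see also {\cite[\S5]{Go05}}]\label{thm:quinn}
Let $e$ be a homeomorphism from $D^j\times\R^{4-j}$, $j\leq2$, onto a smooth manifold, which is a diffeomorphism on the boundary. After composition with a compactly supported homeomorphism fixing the boundary, $e$ is a local diffeomorphism near the core $D^j\times0$ if $j\leq1$, and near a smoothly immersed disc obtained from the core by finger moves if $j=2$.
\end{theorem}

Homeomorphisms of $3$-manifolds can be smoothed by isotopy. So after a change of chart, any handle chart for a smooth domain is a local diffeomorphism on the boundary near $\p D^j\times D^{4-j}$, and the theorem applies to $D^j\times\Int D^{4-j}$.

\subsection{Kinks and tubes}\label{sec:kinks}
A {\em kink} is the trace in $\R^3\times\R$ of the motion in which a straight arc acquires a small curl, the crossing of the curl is changed, and the curl is removed again. A {\em trivial tube} is a connected sum with a small unknotted torus. A {\em standard disc} (resp.\ {\em standard surface}) in $D^2\times\R^2$ is one that is smoothly ambient isotopic to the core with some kinks (resp.\ trivial tubes). To {\em resolve} a double point of an oriented surface is to replace the cone over its Hopf link by the oriented Hopf annulus, pushed into the ball.

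\begin{lemma}\label{lem:kinks}
(a) A generically and properly immersed disc in $D^2\times\R^2$ whose boundary is isotopic to $\p D^2\times0$ becomes standard after finitely many finger moves.

(b) Resolving all double points of a standard disc gives a standard surface.

(c) Let $K_t$, $t\in S^1$, be a loop of long unknots in $\R^3$, except for one transverse crossing change at $t=0$. Then its trace in $\R^3\times S^1$ is isotopic, with compact support, to $\R\times S^1$ with one kink.
\end{lemma}

\begin{proof}
(a) We use the standard facts on finger moves collected in \cite[Chapter 1]{FQ90} and \cite[\S2]{JKRS}. By the Smale--Hirsch theorem the disc is regularly homotopic to a standard disc. A generic regular homotopy can be arranged so that all finger moves precede all Whitney moves. Hence the two discs become isotopic after finger moves on each. The result of a finger move depends only on the homotopy class of the guiding arc, up to meridians at its ends. The complement of a standard disc has fundamental group $\Z$, generated by a meridian. So each finger move on it is the trivial one, which adds two opposite kinks.

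(b) In the motion describing a kink, the resolution replaces the crossing change by two saddles, which split off the little loop and attach it again. This adds a tube along a short arc, and such a tube is trivial.

(c) A crossing change from the unknot to the unknot is nugatory \cite{ST89}. Both lobes of $K_0$ are summands of the unknot, so $K_0$ is isotopic to a planar curl. Thus we may assume that for $t$ near $0$ the loop is the crossing change in a curl. The rest of the loop is a path of long unknots with given ends. The space of long unknots is contractible \cite[Appendix]{Ha83}, so this path can be deformed to the one that removes one curl and creates the other.
\end{proof}

We recall the standard models; see \cite{Ca86}, \cite[Chapters 12, 13]{BKKPR} and \cite[\S2]{Go20}. Let $h=D^2\times D^2$, and call $T=D^2\times\p D^2$ its {\em belt}. Consider a regular neighborhood in $D^2\times\R^2$ of the core with $k\geq1$ kinks, or with $k\geq1$ trivial tubes. A compactly supported homeomorphism of $\R^4$ preserving $E$ carries it to a subset $N\subset h$ such that $h$ is obtained from $N$ by attaching $k$, resp.\ $2k$, standard $2$-handles. We call $N$ a {\em kinky stage}, resp.\ a {\em surface stage}, and these handles its {\em caps}. The caps are disjoint from each other and from $E$. They have handle charts for $E\cup N$, and they meet $\p h$ in their belts, which lie in $\Int T$. For a surface stage, these belts form a {\em ramified Bing double} of $T$: one takes $k$ parallel thin copies of $T$ and replaces each by its Bing double.

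\subsection{Two shrinking lemmas}
The first lemma is Bing's argument \cite{Bi52}; compare \cite{AS89}. We need that the number of steps does not depend on the ramification.

\begin{lemma}\label{lem:bing}
For every $\eps>0$ there is an $m$ with the following property. Starting from the solid torus $T$, replace all solid tori $m$ times by arbitrary ramified Bing doubles. Then an isotopy supported in $\Int T$ gives all resulting solid tori diameter $<\eps$.
\end{lemma}

\begin{proof}
Choose closely spaced meridian discs in $T$, and call their lifts to $D^2\times\R$ walls. Say that a circle has {\em type $r$} if it lifts to a circle which meets no walls other than $r$ consecutive ones $P_1,\dots,P_r$, and crosses each of $P_2,\dots,P_{r-1}$ transversely exactly twice. After one doubling, we can arrange that all core circles have types bounded in terms of the spacing alone.

Close parallel copies of a circle of type $r\geq3$ have type $r$. Such a circle crosses the inner walls in the order $P_2,\dots,P_{r-1},P_{r-1},\dots,P_2$. Cut it just before the first crossing of $P_2$ and just before the second crossing of $P_{r-1}$. Each of the two arcs crosses every inner wall once; one misses $P_1$ and the other misses $P_r$. Make the solid torus very thin and put the two clasps of its Bing double at the cut points. The new cores run back and forth along these arcs, so they have type $r-1$.

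After a bounded number of steps, every solid torus thus lies in one which meets at most two consecutive walls. It remains to squeeze the factor $D^2$.
\end{proof}

The second lemma rests on two results. Freedman's theorem \cite{Fr82} says that every Casson handle is homeomorphic to $D^2\times\R^2$ relative to its boundary. The uniqueness theorem of Conway and Powell \cite{CP21}, which builds on \cite[\S11.7]{FQ90}, says that two locally flat discs in $D^4$ with the same boundary, whose complements have fundamental group $\Z$, are topologically ambient isotopic rel $\p D^4$. The unknotting argument below goes back to Quinn \cite{Qu82} and Gompf \cite{Go05,Go20}.

\begin{lemma}\label{lem:casson}
Let $N^1\subset N^2\subset\dots\subset h$, where $N^1$ is a kinky stage and $N^{l+1}$ arises from $N^l$ by adding a kinky stage inside each cap. Let $Z^l$ be the union of the caps of $N^l$. Then for all sufficiently large $l$:
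\begin{itemize}
\item[(a)] there is a compactly supported homeomorphism $\kappa$ of $\R^4$ with $\kappa(E)=E$ and $\kappa(h)\subset N^l$;
\item[(b)] homeomorphisms of $h$ fixing $\p h$ move $Z^l$ into any neighborhood of $T$.
\end{itemize}
\end{lemma}

\begin{proof}
The set $C=\bigcup_l\bigl(h\setminus(T\cup Z^l)\bigr)$ is a Casson handle. So $\p D^2\times0$ bounds a locally flat disc $\Delta\subset C$ with $\pi_1(C\setminus\Delta)\cong\Z$. By compactness, $\Delta$ misses $Z^l$ for large $l$. A loop in $h\setminus\Delta$ can be pushed off $T$ and off the cocores of $Z^l$, hence into $C\setminus\Delta$. Thus $\pi_1(h\setminus\Delta)$ is cyclic, and it is $\Z$ by Alexander duality. So a homeomorphism $\theta$ of $h$ fixing $\p h$ takes the core to $\Delta$. Extend it by the identity to $\R^4$.

For (a), squeeze $h$ towards its core by a compactly supported homeomorphism preserving the coordinate $x$, and then apply $\theta$. For (b), note that the compact set $\theta^{-1}(Z^l)$ misses the core and $\p D^2\times D^2$, so it can be pushed towards $T$ radially in $y$.
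\end{proof}

\section{Complex analytic preliminaries}\label{sec:hol}

\subsection{Exact domains}
We use the following criterion, which Nemirovski \cite{Ne08} derived from the work of Duval and Sibony \cite{DS95}.

\begin{criterion}
Let $\phi$ be $i$-convex near a domain $V=\{\phi\leq0\}\subset\C^n$. If $-dd^\C\phi$ extends to a K\"ahler form on $\C^n$, then $V$ is rationally convex.
\end{criterion}

We call a domain $V\subset\C^2$, possibly empty, {\em exact} if there are an $i$-convex function $\psi$ on $\C^2$ and a holomorphic function $g$ near $V$ such that
$$
 \phi:=\psi-\Re g
$$
has $0$ as a regular value and $V=\{\phi\leq0\}$. Exact domains are $i$-convex and rationally convex. The slightly larger domains $\{\phi\leq\delta\}$ are again exact. We put $\lambda=-d^\C\psi$ and $\om=d\lambda$, so that
$$
 \lambda=-d^\C\phi+d\Im g\quad\text{near }V.
$$
The K\"ahler gradient $\nabla\phi$ is the Liouville field of $-d^\C\phi$.

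Let $L\subset\C^2\setminus\Int V$ be an arc or a compact surface with $\p L=L\cap\p V$. We say that $L$ is {\em exactly attached} to $V$ if it is tangent to $\nabla\phi$ near $\p L$, and there is a function $v:L\to\R$ with
$$
 dv=\lambda|_L,\qquad v=\Im g\ \text{ near }\p L.
$$
A surface may have finitely many interior conical points, at which $v$ must be continuous. A {\em regular neighborhood} of $L$ in $\C^2\setminus\Int V$ is the union of small balls around the conical points and a thin tubular neighborhood of the rest.

\subsection{Attaching exact submanifolds to exact domains}

\begin{prop}\label{prop:attach}
Let $L$ be exactly attached to an exact domain $V$, and let $O$ be a neighborhood of $L$. Then there are a regular neighborhood $N\subset O$ of $L$ and a homeomorphism $\theta$, supported in $O$ and equal to the identity on $V$, such that $\theta(V\cup N)$ is an exact domain.
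\end{prop}

The existence of $i$-convex neighborhoods of $V\cup L$ is due to Eliashberg \cite{El90}, and rationally convex ones are discussed for discs in \cite[\S3.3]{CE15}. We have to keep track of $g$ as well, so we give an independent proof. Step 2 adapts the method of \cite{DS95}.

\begin{proof}
We first remove the conical points. Near such a point $p$, a $C^2$-small local modification makes $\psi$ equal to its second order Taylor polynomial. In suitable affine coordinates centered at $p$, it then reads $\Re g_p+|z|^2$ with $g_p$ holomorphic. Move $L$ by the corresponding Moser isotopy, which fixes $p$. Every germ of a symplectomorphism fixing $p$ extends to a Hamiltonian diffeomorphism supported near $p$, so we can then make $L$ a cone in the coordinates $z$. Both operations keep $L$ exactly attached. On the cone, $d^\C|z|^2=0$, so the continuous function $v-\Im g_p$ is a constant $c$. Add the small ball $\{|z|\leq r\}$ to $V$, with $g=g_p+r^2+ic$ on it. The rest of $L$ is exactly attached to the enlarged domain. Hence we may assume that $L$ is smooth. Put $K=V\cup L$.

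\smallskip
{\bf Step 1. }Extend $L$ slightly into $V$ along $\nabla\phi$ to a manifold $L^+$, and extend $v$ by $\Im g$. Then $dv=\lambda|_{L^+}$. Call a function {\em almost holomorphic} if its $\dbar$ vanishes to infinite order along $L^+$. Every smooth function on a totally real submanifold has such an extension. We claim that $\psi+iv$ has an almost holomorphic extension $G$ for which
$$
 q:=\psi-\Re G
$$
vanishes together with $dq$ on $L^+$ and has positive definite normal Hessian.

If $L$ is a surface, any extension works. Indeed, $q=0$ and $d^\C q=-\lambda+dv=0$ on $L^+$, so $dq$ vanishes on $TL^+\oplus iTL^+$. The Hessian has $TL^+$ in its kernel and $-dd^\C q=\om$ along $L^+$, so the Hessian is positive on $iTL^+$. If $L$ is an arc, embed $L^+$ in a Lagrangian strip $S$, extend $v$ to a primitive on $S$, and let $G_S$ be the function for $S$. Then take $G=G_S-c\zeta^2$, where $c>0$ is small and $\zeta$ extends almost holomorphically a real function on $S$ vanishing transversely along $L^+$.

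Near $\p L$ the function $G-g$ restricts to $\phi$ on $L^+$. Using an almost holomorphic cutoff, interpolate from it to a small positive constant. We get an almost holomorphic function
$$
 H=a+ib,\qquad |H|<1,
$$
near $L^+$, which is real on $L^+$, positive on $L\setminus\p L$, and equal to $G-g$ on $\{a<a_0\}$ for some $a_0>0$. There we have $\phi=q+a$, and we use this formula to define $\phi$ along the rest of $L$. Note that $b^2=O(q)$.

For small $a_0$, both $H$ and $a|_{L^+}$ are submersions on $\{a<a_0\}$. So we can choose a tubular neighborhood of $L^+$ in which, on this set, $a$ is constant and $b$ is linear along the fibres. Let $X$ be its fibrewise radial vector field. For a small $\delta>0$ put
$$
 \TT=\{q<4\delta,\ a>-5\delta\},\qquad U=\{\phi<\delta\}\cup\TT .
$$
We may assume that $\TT\subset O$ and $Xq\geq q$ on $\TT$.

\smallskip
{\bf Step 2. }{\em For every neighborhood $\Omega$ of $K$ there is a smooth plurisubharmonic function $\psi_1$ on $\C^2$ which is $i$-convex outside a compact subset of $\Omega$, and near $K$ equals $\Re g_1$ for a holomorphic function $g_1$.}

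Let $\alpha:\C^2\to[0,1]$ be supported in $\{\phi<\delta\}$ and equal to $1$ near $V$. Let $\beta$ be almost holomorphic and supported in $\TT$, with $\beta=1$ on $L$ and $|\beta|\leq3/2$. Put
$$
 s_k=\alpha e^{kg}+\tfrac12\beta e^{kG}.
$$
Extend $v$ to $K$ by $\Im g$. The function $s_ke^{-k(\psi+iv)}$ equals $\alpha e^{-k\phi}+\frac12$ on $L$. On $V$ it equals $e^{-k\phi}(1+\frac12\beta e^{kH})$, and $a\leq0$ on $V\cap\TT$. So its real part is at least $1/4$ on $K$.

For every $M$ we have
$$
 |\dbar s_k|e^{-k\psi}\leq|\dbar\alpha|e^{-k\phi}+C_Mkq^Me^{-kq}=O(k^{1-M}).
$$
Apply H\"ormander's theorem \cite[\S4.4]{Ho90} on a large ball with the weight $e^{-2k\psi}$, and then the interior estimate for $\dbar$ on balls of radius $1/k$. We get solutions of $\dbar u_k=\dbar s_k$ with $|u_k|e^{-k\psi}\to0$ locally uniformly. The function $\wt s_k=s_k-u_k$ is holomorphic. For large $k$ we have $\Re(\wt s_ke^{-k(\psi+iv)})>1/5$ on $K$. Hence $\wt s_k$ has a continuous logarithm on $K$, which extends to a holomorphic logarithm $g_1$ near $K$. Off $K$ we have $|\wt s_k|e^{-k\psi}\to0$ locally uniformly. So for large $k$ we can take for $\psi_1$ a regularized maximum of $\log|\wt s_k|$ and $k\psi-\log10$, continued by the second function outside a compact subset of $\Omega$.

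\smallskip
{\bf Step 3. }We construct a shrinking family of $i$-convex neighborhoods of $K$. For $\eps>0$ consider the map
$$
 \xi\mapsto w=a+ib=-\xi-\eps\log\xi,\qquad\Re\xi>0 .
$$
Its derivative has negative real part, so it is injective. Its boundary values show that its image is
$$
 P_\eps=\{|b|<\eps\pi/2+e^{-a/\eps}\}.
$$
Let $\xi=\xi_\eps(w)$ be the inverse, restricted to $|w|<1$. Its domain grows with $\eps$ and contains all such $w$ with $a\leq0$ or $b=0$. We have
$$
 \Re\xi=-a-\eps\log|\xi|,\qquad b=-\Im\xi-\eps\arg\xi .
$$
These identities show that $|\xi|\geq1$ would force $|w|\geq1$. Hence $|\xi|<1$, and for small $\eps$
\begin{equation}\label{eq:size}
 \max(-a,0)<\Re\xi\leq\max(-a,0)+\eps\log(1/\eps).
\end{equation}
Put $\mu=\xi/(\xi+\eps)$. Differentiation gives $\xi'=-\mu$, $\xi''=\eps\xi(\xi+\eps)^{-3}$ and $\p_\eps\xi=-\mu\log\xi$. The numbers $\mu$ and $-\log\xi$ have positive real parts. Their imaginary parts have the signs of $-b$ and $b$, respectively. Therefore
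\begin{equation}\label{eq:signs}
 |\xi'|\leq1,\qquad|\xi''|\leq|\xi+\eps|^{-1},\qquad b\Im\xi'\geq0,\qquad\p_\eps\Re\xi>0.
\end{equation}

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ exactly on $(-\infty,-2\delta]$ and equal to $1$ on $[-\delta,\infty)$. Write $\xi$ for $\xi_\eps\circ H$, and define
$$
 \sigma_\eps=\phi+\chi(a)\,\eps\log|\xi|-\eps^3,\qquad
 \rho_\eps=\phi+\chi(a)\bigl(\eps\log|\xi|-\eps^3\bigr).
$$
We set $\chi(a)=0$ outside $\TT$, which is consistent because $a<-3\delta$ on $U\cap\p\TT$. These functions are smooth on $U\setminus\{z\in\TT\mid H(z)\notin P_\eps\}$, and $\sigma_\eps\leq\rho_\eps\leq\phi$. On $\TT_1=\TT\cap\{a\geq-\delta\}$ they both equal $q-\Re\xi-\eps^3$. Outside $\TT_1$ they converge to $\phi$ in $C^2$ as $\eps\to0$, because $|\xi|>\delta$ on $\TT\setminus\TT_1$. Put
$$
 V_\eps=\{\sigma_\eps\leq0\}\ \supset\ V'_\eps=\{\rho_\eps\leq0\}\ \supset\ K .
$$
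For small $\delta$, and then for all sufficiently small $\eps$, the following hold.

(i) {\em The sets $V_\eps$ are compact and shrink to $K$.} Where $H$ approaches $\p P_\eps$, we have $\Re\xi\to0$ and $q\geq\mathrm{const}\cdot\eps^2>\eps^3$, so $\sigma_\eps>0$. By \eqref{eq:size}, at each point of $V_\eps$ one of $\phi$ and $q$ is at most $O(\eps\log(1/\eps))$.

(ii) {\em Both functions are $i$-convex near $V_\eps$.} This is clear outside $\TT_1$. On $V_\eps\cap\TT_1$ we have $q\leq\Re\xi+\eps^3\leq|\xi+\eps|$, so $q|\xi''|\leq1$. Since $H$ is almost holomorphic,
$$
 \p\dbar(\xi_\eps\circ H)=\xi''\,\p H\wedge\dbar H+\xi'\,\p\dbar H=O(q)
$$
uniformly in $\eps$. So $-dd^\C\sigma_\eps=\om+O(\delta)$ there.

(iii) {\em Both zero sets are regular, and in $\TT$ they are outward transverse to $X$.} Outside $\TT_1$ this follows from the convergence to $\phi$, because on $\p V\cap(\TT\setminus\TT_1)$ we have $X\phi=Xq\geq q=-a\geq\delta$. On the zero set in $\TT_1$ we have $q\geq\eps^3$. Where $a<a_0$, \eqref{eq:signs} gives $X\sigma_\eps=Xq+b\Im\xi'>0$. Where $a\geq a_0$, we have $|\xi'|\leq|\xi|/\eps\leq e^{-a_0/\eps}/\eps$, which is negligible against $Xq\geq\eps^3$.

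(iv) {\em We have $\p_\eps\sigma_\eps<0$.} This follows from \eqref{eq:signs}, as $\eps\log|\xi|=-a-\Re\xi$.

Consequently the $i$-convex hypersurfaces $\p V_\eps$, $0<\eps<2\eps_0$, are the level sets $\{\tau=\eps\}$ of a smooth function $\tau$ without critical points.

\smallskip
{\bf Step 4. }{\em For small $\eps$ the domain $V'_\eps$ is exact.} Apply Step 2 with $\Omega=\Int V_{\eps_0}$, and take $\eps$ so small that $\psi_1=\Re g_1$ near $V_\eps$. For large $C$ the function $e^{C\tau}$ is $i$-convex near $\{\eps\leq\tau\leq\eps_0\}$. Choose $\eps'$ slightly larger than $\eps$, and then $C'$ large. A regularized maximum of $\rho_\eps$ and $C'(e^{C\tau}-e^{C\eps'})$ near $\p V_{\eps'}$ joins these two functions to an $i$-convex function $\rho$ near $V_{\eps_0}$, which equals $\rho_\eps$ near $V_\eps$. Extend $\rho$ to a smooth function on $\C^2$ with compact support. For large $C''$ the function $C''\psi_1+\rho$ is $i$-convex on $\C^2$. Near $V'_\eps$ it equals $\Re(C''g_1)+\rho_\eps$, as required.

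\smallskip
{\bf Step 5. }By (iii), $V'_\eps$ meets each ray in a fibre of $\TT$ in a segment $\{q\leq R\}$, where $R$ depends continuously on the ray. We have $R=-a$ where $a\leq-2\delta$, and $\max(-a,0)<R<3\delta$ elsewhere. Outside $\TT$ the sets $V'_\eps$ and $V$ agree. The set $N=\{q\leq2\delta\}\setminus\Int V$ is a tubular neighborhood of $L$ in $\C^2\setminus\Int V$. On each ray with $a>-2\delta$, let $\theta$ act on $q$ by the piecewise linear homeomorphism of $[\max(-a,0),3\delta]$ sending $2\delta$ to $R$. Extend $\theta$ by the identity. Then $\theta(V\cup N)=V'_\eps$.
\end{proof}

\section{Symplectic preliminaries}\label{sec:symp}

\subsection{Families of plane curves}
A {\em long curve} is an immersion $\gamma=(x,y):\R\to\R^2$ which agrees with the positively oriented $x$-axis outside a compact set. Put $z(s)=\int_{-\infty}^sy\,dx$, and call $\hgt(\gamma)=z(+\infty)$ the {\em height}. A {\em crossing} is a pair $s<s'$ with $\gamma(s)=\gamma(s')$. Its {\em action} is $\Delta z=z(s')-z(s)$. A curve is {\em generic} if it has only transverse double points, and a {\em curl} is a generic curve with one crossing. The action of a clockwise curl is the area of its loop.

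For a family $\gamma_t$ put $u=z_t-yx_t$, where subscripts denote derivatives. Then $u_s=y_tx_s-y_sx_t$ and $dz=y\,dx+u\,dt$. So the {\em trace}
$$
 (s,t)\mapsto(x,y,t,u)
$$
is a Lagrangian immersion with primitive $z$. If the height is constant, the trace is the zero section for large $|s|$. Its double points are the crossings with $\Delta u=0$. At a transverse crossing, $\Delta u$ is the $t$-derivative of the action.

Suppose one family ends at a generic curve where another begins, and at each crossing $\Delta u$ has the same nonzero sign for both. These signs impose open convex conditions on the velocity. So we can smooth the concatenation without creating double points of the trace, and we will do so tacitly. We need three kinds of families.

\smallskip
{\em Birth.} Let $\gamma=(X,Y)$ be a curl of height zero, with primitive $Z$. Take the axis for $t\leq0$ and $t\gamma$ for $t>0$. For $t>0$ the trace is $t\cdot(X,Y,1,2Z-XY)$. The whole trace is thus a cone, smooth and embedded away from the origin. The same operation can be performed on any straight motionless arc of a moving curve. This changes the local picture by a rigid motion of the plane and by adding a function of $t$ to $u$, which are symplectomorphisms. The actions of the other crossings are not affected.

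\begin{lemma}[Growth]\label{lem:growth}
Let $\gamma_0$ be generic and $\gamma_1=\theta\circ\gamma_0$, where $\theta$ is a diffeomorphism supported in an open square. Then an isotopy supported in the square carries $\gamma_0$ to $\gamma_1$ so that the height and all actions are affine functions of $t$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the area form. The group of compactly supported area preserving diffeomorphisms of the square is connected. So Moser's argument gives an isotopy $\theta_t$ from the identity to $\theta$ with $\theta_t^*\sigma=(1-t)\sigma+t\theta^*\sigma$. By Stokes' theorem, the height and the actions of $\theta_t\circ\gamma_0$ are, up to constants, integrals of $\theta_t^*\sigma$ over fixed $2$-chains.
\end{proof}

The local model in the next proof is the known clasp move; see e.g.\ \cite{CLLMPT}.

\begin{lemma}[Cancellation]\label{lem:cancel}
Let $\gamma$ consist of a clockwise curl followed by a disjoint counterclockwise one, both of height zero and located in $\{x>2\}$. Then there is a family of curves of height zero from $\gamma$ to the axis, supported in $\{x>2\}$, whose trace has exactly one double point. This point is transverse and has $\Delta z=0$. At the start both actions increase in absolute value.
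\end{lemma}

\begin{proof}
The lift $(x,y,z)$ of $\gamma$ is a long Legendrian knot in $J^1(2,\infty)\cong J^1\R$. Long and closed Legendrian knots have the same classification \cite{FT97}, and smoothly trivial ones are determined by $(tb,rot)$ \cite{EF09}. The axis corresponds to $(-1,0)$. The lift of $\gamma$ is smoothly trivial with two negative crossings, so it corresponds to $(-3,0)$.

Take the front of the standard unknot together with a slightly shifted vertical copy. Interchange the two upper arcs over an interval, so that their difference is
$$
 d(x,t)=tx-x^3/3
$$
near $x=0$ and has no zeros elsewhere. Here $|t|$ is small. This front has four cusps, two negative crossings near the cusps, and $k$ positive crossings, where $k=1$ for $t<0$ and $k=3$ for $t>0$. It represents the $(2,k-2)$ torus knot, which is trivial, with $tb=k-4$ and $rot=0$. Take the connected sum with the axis and add Legendrian isotopies before and after. We obtain a family of long Legendrian curves from the lift of $\gamma$ to the axis. It is embedded except at the point $x=t=0$ of the model.

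Now multiply $y$ and $z$ by $e^{Ct}$, normalized to be $1$ at the start. Up to a positive factor, $\Delta u$ becomes $\Delta u+C\Delta z$. Near the singular point the crossings are given by $t=x^2$, and there $(\Delta u,\Delta z)=\pm(x,\frac23x^3)$. So for every $C>0$ the sum vanishes only at $x=0$. The remaining crossings form a compact set on which $\Delta z\neq0$, so for large $C$ the sum has the sign of $\Delta z$ there. The one double point has action zero. It is transverse because $e^{Ct}d$ has a nondegenerate critical point at the origin.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:annulus}}
We construct a periodic family in a bounded region whose height is arbitrarily large. The height is stored in a nest of curls. In each period, one curl is born at the center of the nest and the outermost one is taken off and cancelled.

\smallskip
{\bf Step 1. }An {\em $n$-nest} is a long curve obtained, up to a compactly supported diffeomorphism, from a clockwise curl by inserting $n-1$ times a small clockwise curl on the most recently created loop. Its $n$ loops are nested. Number the crossings from the inside, and let $a_j$ be their actions, with $a_0=0$. Then $a_j-a_{j-1}$ is the area enclosed by the $j$-th loop. Inserting an $n$-nest on the loop of a clockwise curl gives an $(n+1)$-nest.

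Fix an $n$-nest $\beta$, supported in the interior of $Q=[-1,1]^2$, whose innermost loop has area $1$. Then $a_j-a_{j-1}\geq1$. Deleting all loops leaves an embedded arc across $Q$, so
\begin{equation}\label{eq:height}
 \hgt(\beta)\geq a_n-2\geq n-2 .
\end{equation}

\smallskip
{\bf Step 2. }We define a family $\ell_t$ of curves of height zero which is independent of $n$. Consider the clockwise curl which follows the axis to $(5,0)$ and then passes, with rounded corners, through
$$
 (5,-3),\quad(r,-3),\quad(r,3),\quad(7,3),\quad(7,0).
$$
Let $r$ move from $-2$ to $3$, so that the strand $\{x=r\}$ sweeps across $Q$. At the same time push the bottom side downwards near $x=4$. This adds the rate of gain of area to $u$ on all later parts of the curve. We push so fast that $u>1$ on the sweeping strand. Keep the height zero by a bump over $8<x<9$.

Next, still pushing the bottom side, create a counterclockwise curl further to the right by a birth. Then apply Lemma~\ref{lem:cancel} to arrive at the axis. Throughout this family the initial segment $(-\infty,2]\times0$ is motionless, and no other part of the curve enters $Q$ except the sweeping strand. The family is supported in a square $(-R,R)^2$.

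\smallskip
{\bf Step 3. }Insert $\beta$ into the initial segment of $\ell_t$. Push an arc of its innermost loop outwards very slowly during the whole family. Then all its actions increase. As $|u|<1$ on the nest, we have $\Delta u>0$ at its crossings with the sweeping strand. On the rest of the curve, $u$ changes by a small function of $t$. So the only double point of the trace is that of Lemma~\ref{lem:cancel}. Finally, still pushing, create a tiny clockwise curl by a birth on a straight motionless arc of the innermost loop.

The first and last curves of this family are both $(n+1)$-nests, related by a diffeomorphism supported in $(-R,R)^2$. The actions of the last one are as close as we like to
$$
 0,\ a_1,\ \dots,\ a_{n-1},\ a_n .
$$
The actions of the first one are
$$
 a_1,\ a_2,\ \dots,\ a_n,\ \hgt(\beta)+A,
$$
where $A>4$ is the area of the loop for $r=-2$. By Step 1, each entry of the second list exceeds the corresponding entry of the first by at least $1$. So Lemma~\ref{lem:growth} leads from the last curve back to the first with all actions strictly increasing. This closes up the family.

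The height stays within $1$ of $\hgt(\beta)$. We make it equal to $\hgt(\beta)$ by a bump of bounded size over $R<x<R+1$, and rescale $t$ to have the period of $S^1$. The trace is an annulus $\Gamma_n$ with two conical points and one transverse double point of action zero. It is the zero section outside a compact subset of $\{|x|,|y|<R'\}$, where $R'$ is independent of $n$. Its primitive is $0$ on the left end and $\hgt(\beta)$ on the right end.

\smallskip
{\bf Step 4. }The slices $\{t=\mathrm{const}\}$ of $\Gamma_n$ are long knots in $(x,y,u)$-space, with one transverse crossing change. The arc created at a birth is unknotted, since it has a diagram with one crossing. So we can replace its conical growth by a smooth isotopy in a small ball. The trace of an isotopy of an unknotted arc is a boundary parallel disc. Hence the conical points are unknotted, and this replacement is the smoothing of $\Gamma_n$. All its nonsingular slices are isotopic. They are unknots, because one of them has a nest as its diagram. By Lemma~\ref{lem:kinks}(c), the smoothing is isotopic to the zero section with one kink.

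\smallskip
{\bf Step 5. }The map $(x,y,t,u)\mapsto(\mu x,\nu y,t,\mu\nu u)$ multiplies $y\,dx+u\,dt$ by $\mu\nu$. Put $\nu=2R'c/\hgt(\beta)$. By \eqref{eq:height} we can choose $n$ with $|\nu|R'<\eta$. Then put $\mu=1/(2R'm)$, with $m$ so large that the image of $\Gamma_n$ lies in $\{|u|<\eta\}$. Place $m$ translates of this image side by side over $0<x<1$. The result satisfies (a) and (b). The isotopy of Step 4 can be compressed into any open box $\{x_0<x<x_1,\ |y|<\eta,\ |u|<\eta\}$ containing the nontrivial part of the annulus, and this gives (c).\qed

\subsection{Finger moves and resolution of double points}

\begin{lemma}\label{lem:finger}
Up to smooth isotopy, a finger move on an immersed Lagrangian surface can be performed through Lagrangian immersions, in any neighborhood of its guiding arc.
\end{lemma}

\begin{proof}
Adjust the arc near its ends and apply the isotropic neighborhood theorem. This gives Darboux coordinates in which the arc is $\{x=0,\ y_2=0,\ 0\leq y_1\leq1\}$, and the two sheets are $\{y=(0,0)\}$ and $\{y=(1,0)\}$. Deform the first sheet through the graphs of $t\,d\bigl(\alpha(x_1)\beta(x_2)\bigr)$, $t\in[0,1]$. Here $\beta$ is a bump function whose only critical point in $\{\beta>0\}$ is a nondegenerate maximum $\beta(0)=1$. The function $\alpha\geq0$ is a very small bump, whose derivative consists of a narrow peak of height slightly above $1$ followed by a very shallow negative tail. The graphs stay near the arc. They meet the second sheet exactly where $x_2=0$ and $t\alpha'(x_1)=1$. So there is one tangency, creating two double points, and this is a finger move along the arc.
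\end{proof}

\begin{lemma}\label{lem:resolve}
Let $p$ be a transverse double point of an oriented exactly attached surface. Then the surface can be changed near $p$ to an exactly attached surface with an unknotted conical point instead of $p$. After smoothing, the change is the resolution of $p$.
\end{lemma}

\begin{proof}
In a Darboux chart the surface is $\R^2\cup i\R^2$. Its link is Legendrian isotopic to the standard unknot together with a small vertical shift. This front has two crossings, and its three bounded faces are bigons. For either relative orientation, one of them has oppositely directed upper and lower arcs. Pinch these two arcs, replacing them by a pair of facing cusps. There is an embedded Lagrangian saddle cobordism in the symplectization, with the pinched knot at the negative end and the Hopf link at the positive end, on which the Liouville form has a primitive vanishing near both ends \cite{EHK16}.

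The chosen bigon is part of the oriented checkerboard surface, which is the Hopf annulus. The pinch cuts this annulus into a disc. So the pinched knot is trivial, and the cobordism together with that disc is the annulus pushed into the ball. View the symplectization as $\C^2\setminus0$, scale the cobordism into the chart, and add the origin. The two sheets had the same value of $v$ at $p$, so $v$ extends over the new piece.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We use the Gromov--Lees $h$-principle in the following form \cite[Chapter 16]{EM02}. Let a map of $D^2$ to an exact symplectic $4$-manifold be a Lagrangian immersion near $\p D^2$ and have symplectic area zero. Suppose that its differential near $\p D^2$ extends to a Lagrangian monomorphism of $TD^2$ covering the map. Then it is homotopic, relative to a neighborhood of $\p D^2$, to a Lagrangian immersion.

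\begin{prop}\label{prop:handles}
Let $e$ be a $j$-handle chart for an exact domain $V$. Each of the following can be achieved by a change of chart.
\begin{itemize}
\item[(a)] If $j\leq1$: $V\cup e(h)$ is an exact domain.
\item[(b)] If $j=2$: $V\cup e(N)$ is an exact domain for some kinky stage $N$.
\item[(c)] If $j=2$: $V\cup e(N)$ is an exact domain for some surface stage $N$.
\end{itemize}
\end{prop}

\begin{proof}
(a) By Theorem~\ref{thm:quinn} we may assume that $e$ is a local diffeomorphism near the core. If $j=0$, add to $V$ a small ball around $e(0)$, as at the start of the proof of Proposition~\ref{prop:attach}. If $j=1$, make the image of the core tangent to $\nabla\phi$ near its ends. Inserting a thin helix changes the integral of $\lambda$ by any prescribed amount, and in dimension four it does not change the isotopy class. So the arc can be exactly attached, and Proposition~\ref{prop:attach} applies. In both cases the change of chart comes from uniqueness of tubular neighborhoods in the source of $e$.

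(b) By Theorem~\ref{thm:quinn} we may assume that $e$ is a local diffeomorphism near an immersed disc bounded by $\p D^2\times0$. We work near its image. Approximate its boundary by a smoothly isotopic Legendrian knot $\Lambda\subset\p V$, and make the disc tangent to $\nabla\phi$ near $\Lambda$. It is then Lagrangian near $\Lambda$, and its area is $\int_\Lambda\lambda=\int_\Lambda d\Im g=0$. The obstruction to extending the Lagrangian monomorphism lies in $\pi_1U(2)=\Z$. The two stabilizations of $\Lambda$ change it by $\pm1$, so we can make it vanish. Apply the $h$-principle to a slightly smaller disc, in the part of our neighborhood outside $V$. We obtain a generically immersed Lagrangian disc $L$ attached along $\Lambda$.

By Lemma~\ref{lem:kinks}(a), $e^{-1}(L)$ becomes standard after finger moves along some disjoint smooth arcs. Apply Theorem~\ref{thm:quinn} to thin $1$-handles around the middle parts of these arcs, away from $e^{-1}(L)$. This makes $e$ a local diffeomorphism near the arcs too. By Lemma~\ref{lem:finger} we may therefore assume that $e^{-1}(L)$ is standard.

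On the source disc, $\lambda$ has a primitive $v$ which equals $\Im g$ near the boundary. Let $p_1,p_2$ be the preimages of a double point, and suppose $c=v(p_2)-v(p_1)\neq0$. Take a small annulus around $p_1$ and a Weinstein neighborhood of it which meets $L$ only in the zero section. Insert the annulus $\Gamma$ of Theorem~\ref{thm:annulus}, with $x$ increasing towards $p_1$. On this neighborhood $\lambda$ differs from $y\,dx+u\,dt$ by an exact form. So $v$ increases by $c$ on the enclosed disc, it is unchanged outside the annulus, and it takes equal values on the two sheets at each new double point. Do this for all double points of $L$. If there are none, insert one such annulus anywhere.

The result is exactly attached, and its smoothing is the image under $e$ of a standard disc with at least one kink. A regular neighborhood of the singular disc is also one of its smoothing. So Proposition~\ref{prop:attach} gives the claim.

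(c) Before applying Proposition~\ref{prop:attach} in (b), remove all double points by Lemma~\ref{lem:resolve}. The smoothing is then a standard surface by Lemma~\ref{lem:kinks}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
A {\em presentation} of $W$ consists of the following data:
\begin{itemize}
\item a tame domain $A\subset W$;
\item finitely many $2$-handle charts $e_i$ for $A$, with disjoint images $B_i$ and handles $h_i$, such that $W=A\cup\bigcup h_i$;
\item a homeomorphism $f$ of $\C^2$ such that $f(A)$ is an exact domain.
\end{itemize}
We apply Proposition~\ref{prop:handles} to charts of the form $f\circ e$. A change of chart then amounts to composing $f$ on the right with a homeomorphism supported in the image of $e$.

Since $W$ has an exterior collar, its handles have charts, and we take them in the given neighborhood. Start with the empty domain and apply Proposition~\ref{prop:handles}(a) to the $0$- and $1$-handles. This gives a presentation, whose homeomorphism $f_0$ is isotopic to the identity.

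\smallskip
{\bf Step 1. }We describe three ways of refining a presentation. In each, $f$ changes only on compact subsets of the $B_i$. The new handles lie in the old ones, and the new charts are taken relatively compact in the old ones.

(K) Apply Proposition~\ref{prop:handles}(b) to each handle, add the kinky stages to $A$, and take their caps as the new handles. Choose the new charts disjoint from the old $A$. Then the image of the old $A$ is unchanged, also when (K) is repeated.

(S) Do the same with surface stages, using Proposition~\ref{prop:handles}(c).

(D) Given $\eps>0$, make the $f$-images of the handles smaller than $\eps$, as follows. First compose $f$ with homeomorphisms of the charts which preserve $x$ and squeeze $y$, so that the images of all discs $\{x\}\times D^2\subset h_i$ are very small. Decompose each core disc, relative to its boundary, into very small $2$-dimensional handles, and multiply these by $D^2$. This decomposes $h_i$, relative to $A$, into handles of index $\leq2$ with very small $f$-images. Apply Proposition~\ref{prop:handles}(a) to the $0$-handles and then to the $1$-handles, each time using disjoint charts with very small images. This changes $f$ very little. The $2$-handles are the new handles.

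\smallskip
{\bf Step 2. }We construct presentations $(A_k,h_i^k,B_i^k,f_k)$ and homeomorphisms $p_k$ of $\C^2$ with $p_k(W)=W$, starting from the one above and $p_0=\mathrm{id}$. We also construct exact domains $V_k$. They will have the following properties.
\begin{enumerate}
\item[(i)] The maps $f_k^{-1}f_{k+1}$ and $p_k^{-1}p_{k+1}$ are compactly supported in $\bigcup_iB_i^k$, and each $B_j^{k+1}$ is relatively compact in some $B_i^k$.
\item[(ii)] For $k\geq1$, the sets $f_k(B_i^k)$ and $p_k(B_i^k)$ have diameter $<2^{-k}$.
\item[(iii)] We have $f_l(W)\subset V_k$ for all $l>k$. For $k\geq1$, $V_k$ lies in the $2^{1-k}$-neighborhood of $f_k(W)$.
\end{enumerate}
Suppose the $k$-th data are given, and drop the index.

{\em Trapping $W$ in an exact domain.} Repeat (K) until Lemma~\ref{lem:casson} applies in every handle, and call the result $(A',f')$. Part (a) of that lemma gives a homeomorphism $\kappa$, supported in the $B_i$, with $\kappa(A)=A$ and $\kappa(W)\subset A'$. Return to the original $A$ and $h_i$, but replace $f$ by $f'\kappa$. This is a presentation, since $f'\kappa(A)=f(A)$. The new image of $W$ lies in the exact domain $f'(A')$, and $f'(A')\subset f(A\cup\bigcup B_i)$. Let $V_k$ be a slight exact enlargement of $f'(A')$. Shrink the charts so that their images lie in $V_k$. All later changes take place in these charts, so (iii) will hold.

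{\em Making the belts small.} The map $p$ is uniformly continuous on the belts of the $h_i$. Choose $m$ from Lemma~\ref{lem:bing} accordingly, and apply (S) $m$ times. Extend the isotopies of that lemma across bicollars of the old belts. We get a homeomorphism supported in the charts and preserving $W$. After composing $p$ on the right with it, the $p$-images of the new belts have diameter $<2^{-k-1}$.

{\em Making the handles small.} Repeat (K) until Lemma~\ref{lem:casson} applies in each of these new handles. Compose $p$ on the right with the homeomorphisms of Lemma~\ref{lem:casson}(b), extended by the identity. They preserve $W$, and we can arrange that the $p$-images of the resulting handles have diameter $<2^{-k-1}$. Finally apply (D) with $\eps=2^{-k-1}$ and shrink the charts. This gives the $(k+1)$-st data.

\smallskip
{\bf Step 3. }Put $F_k=f_kp_k^{-1}$. By (i), $F_k$ and $F_{k+1}$ agree outside the sets $p_k(B_i^k)$, and both map $p_k(B_i^k)$ onto $f_k(B_i^k)$. So by (ii),
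$$
 |F_{k+1}-F_k|\leq2^{-k},\qquad|F_{k+1}^{-1}-F_k^{-1}|\leq2^{-k}\qquad(k\geq1).
$$
Hence $F_k$ converges uniformly to a homeomorphism $F$. The map $f_0^{-1}F$ is compactly supported in the disjoint charts $B_i^0$. By Alexander's trick, $F$ is isotopic to the identity within the given neighborhood.

The set $W'=F(W)$ is the Hausdorff limit of the sets $F_k(W)=f_k(W)$. By (iii), $W'=\bigcap_kV_k$, so $W'$ is rationally convex.

By (i) and (ii), the set $S=\bigcap_k\bigcup_if_k(B_i^k)$ is compact and totally disconnected. A point outside $S$ has a neighborhood which misses $\bigcup_if_k(B_i^k)$ for some $k$. There $W'$ coincides with the $i$-convex domain $f_k(A_k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
A pseudoconvex open set has an exhausting $i$-convex Morse function, and all its indices are $\leq2$. This proves the ``only if'', and reduces the last sentence to the ``if''.

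For the ``if'', call a tame domain $A\subset U$ {\em admissible} if every sufficiently large regular sublevel set of the given function arises from $A$ by adding a collar and handles of index $\leq2$. Compactly supported homeomorphisms of $U$ preserve this property, since they preserve all large sublevel sets. We construct exhausting regular sublevel sets $W_k$, admissible domains $A_k$, and compactly supported homeomorphisms $F_k$ of $U$ such that:
\begin{itemize}
\item $W_k\subset\Int A_k$, and $F_k(A_k)$ is an exact domain;
\item $F_{k+1}$ is isotopic to $F_k$ rel $W_k$, and $F_k(A_k)\subset F_{k+1}(W_{k+1})$.
\end{itemize}
Start with $W_0=A_0=\emptyset$ and $F_0=\mathrm{id}$.

Given the $k$-th data, choose $W_{k+1}$ large. Absorbing the collar gives a compactly supported homeomorphism $\mu$ of $U$, isotopic to the identity rel $W_k$, such that $\mu(W_{k+1})$ is $A_k$ with handles of index $\leq2$ attached in order of index. Choose their charts in $U\setminus W_k$. Starting from $f=F_k$, apply Proposition~\ref{prop:handles}(a) to the $0$- and $1$-handles, and then perform the trapping step of the previous proof. We obtain $A'$, $f'$ and $\kappa$ such that $f'(A')$ is exact, $\mu(W_{k+1})$ is $A'$ with $2$-handles attached, and
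$$
 F_k(A_k)\subset f'\kappa\mu(W_{k+1})\subset f'(A').
$$
In particular, $A'$ is admissible. Put $F_{k+1}=f'\kappa\mu$, and let $A_{k+1}$ be the preimage under $F_{k+1}$ of a slight exact enlargement of $f'(A')$. It is the image of $A'$ under a compactly supported homeomorphism, so it is admissible. This completes the induction.

The concatenated isotopies are eventually constant on every compact set. So they define a topological isotopy from the inclusion to an open embedding $F$ with $F=F_k$ on $W_k$. Since $F(W_k)\subset F_k(A_k)\subset F(W_{k+1})$, the set $F(U)$ is rationally convex.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complex}]
A fine triangulation gives a regular neighborhood $W$ of $K$ which is a tame $2$-handlebody with arbitrarily small handles. The homeomorphism constructed in the proof of Theorem~\ref{thm:compact} is a product of three homeomorphisms, supported in disjoint charts of the $0$-, $1$- and $2$-handles respectively. So it can be taken arbitrarily close to the identity. Hence an arbitrarily small homeomorphism moves $K$ to a tame $2$-complex which has a rationally convex compact neighborhood within any prescribed distance of it.

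Repeat this, obtaining complexes $K_j$ with such neighborhoods $Y_j$ within distance $1/j$. Choose each homeomorphism so small that the compositions and their inverses converge uniformly, and $K_l\subset Y_j$ for all $l\geq j$. The limit $F$ is a homeomorphism as close to the identity as we wish, and $F(K)=\bigcap_jY_j$ is rationally convex.
\end{proof}

\end{document}
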